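# Sunflower-free families below the Naslund–Sawin bound, and four-term progressions in $\mathbb Z_4^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a family of subsets of $[n]$ with no 3-sunflower has $O(1.8505^n)$ members. Thus the Naslund–Sawin base $3/2^{2/3}\approx1.8899$, unchanged since 2016, is not the true growth rate. For $k$ petals we obtain the base $2-2/(ek^2)$, improving the recent $2-1/(16k^3)$ of Bucić, He and Lee. We split the space into fibres and apply the polynomial method only along the fibres. The same approach shows that subsets of $\mathbb Z_4^n$ with no four-term progression are exponentially small.

## 1. Introduction

### 1.1 Sunflowers

A *$k$-sunflower* consists of $k$ distinct sets whose pairwise intersections are all equal. Throughout, $k\ge3$. Let $F_k(n)$ be the largest size of a $k$-sunflower-free family of subsets of $[n]$. The Erdős–Szemerédi problem [ES] concerns the growth rate
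$$\mu_k=\limsup_{n\to\infty}F_k(n)^{1/n}.$$
The best previous bounds are as follows.

* Naslund and Sawin [NS], building on [CLP, EG, T], proved $\mu_3\le 3/2^{2/3}=1.8898\ldots$. Ahmadi and Norouzi [AN] gained a polynomial factor in $F_3(n)$. Whether the base is optimal remained open.
* Bucić, He and Lee [BHL] proved $F_k(n)\le 3\,(2-1/(16k^3))^n$. This established the conjecture that $\mu_k<2$ for all $k$.
* Deuber, Erdős, Gunderson, Kostochka and Meyer [D+] proved the lower bounds $\mu_3\ge1.551$ and $\mu_k\ge 2-O(\log\log k/k)$.

Our main theorem improves the upper bound for every $k$. Put
$$\sigma_k=1-\frac2k\Big(1-\frac2k\Big)^{(k-2)/2}.$$

**Theorem 1.** For all $k\ge3$ and $n\ge1$,
$$F_k(n)\le 3k(n+1)\big(1+\sigma_k^{1/k}\big)^n .$$
In particular,
$$\mu_3\le 1+\Big(1-\frac{2}{3\sqrt3}\Big)^{1/3}<1.8505,\qquad\text{and}\qquad \mu_k\le 2-\frac{2}{ek^2}\quad\text{for all }k.$$

| $k$ | previous bound on $\mu_k$ | Theorem 1 |
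|---|---|---|
| 3 | 1.8899 | 1.8505 |
| 4 | 1.9991 | 1.9307 |
| 5 | 1.9995 | 1.9598 |

The method also gives an inequality that does not depend on the size of the ground set. Let $\partial_d\mathcal F$ denote the family of $d$-sets contained in some member of $\mathcal F$.

**Theorem 2.** Let $\mathcal F$ be a $k$-sunflower-free family of $w$-sets, and let $d=\lfloor (k-2)w/k\rfloor$. Then
$$|\mathcal F|\le k^{\,w-d+1}\,|\partial_d\mathcal F|.$$

For $k=3$ and a ground set of size $N$, this gives $|\mathcal F|\le 9(27eN/w)^{w/3}$. That improves on the general bound $(C\log w)^w$ of [ALWZ, BCW] whenever $N=o(w\log^3w)$.

In the vector problem of Alon, Shpilka and Umans [ASU], $k$ distinct vectors in $[D]^n$ form a sunflower if, in each coordinate, their entries are all equal or all distinct. Let $V_k(D,n)$ be the largest size of a subset of $[D]^n$ with no such $k$ vectors. The previous bound [BHL] was
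$$V_k(D,n)\le\big((4k^2)^{1/(k-1)}D^{1-1/(k-1)}\big)^n .$$

**Corollary 3.** For all $k\ge 3$ and $D,n\ge1$,
$$V_k(D,n)\le\big((ek^2/2)^{2/k}D^{1-2/k}\big)^n,\qquad V_3(D,n)\le(4D^{1/3})^n.$$

For $k=3$, the exponent of $D$ was $2/3$ in [NS] and $1/2$ in [BHL].

### 1.2 Progressions

Let $r_k(G)$ be the largest size of a subset of $G$ with no $k$ distinct elements in arithmetic progression. Pach and Palincza [PP] proved that $r_k(\mathbb Z_m^n)$ is exponentially smaller than $m^n$ when $6\mid m$ and $k\in\{4,5,6\}$. To our knowledge, these were the only cases known with $k\geq 4$.

Their proof needs two different primes, so it does not apply to a $p$-group. The smallest remaining case is $k=m=4$, which was studied by Elsholtz and Pach [EP]. There the density Hales–Jewett theorem gives $o(4^n)$. We settle this case.

**Theorem 4.** For all $n\ge1$,
$$r_4(\mathbb Z_4^n)\le 3.977^n,\qquad r_{12}(\mathbb Z_{12}^n)\le 2\,(0.9996\cdot12)^n .$$

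### 1.3 Method and credit

Our use of fibres resembles that of [PP], which views a subset of $\mathbb Z_3^n\times\mathbb Z_2^n$ as a system of subsets of the first factor. The second factor serves only as an index set. The polynomial method enters in the first factor alone, and the forbidden configuration becomes a condition relating different fibres.

For sunflowers we use a different product decomposition for each member $A$ of the family, namely
$$2^{\Omega}=2^{A}\times2^{\Omega\setminus A},$$
where $\Omega$ is the ground set. We give the $k$ prospective sets disjoint portions of $\Omega\setminus A$. The sunflower condition then holds automatically in the second factor, which becomes a mere index set. The testing polynomial therefore involves only the elements of $A$, while the number of available sets still grows with the second factor. This is the source of the gain over [NS] and [BHL], whose polynomials test every coordinate.

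Several ingredients are borrowed.

* For $k=3$, our polynomial is that of [NS] restricted to $A$.
* Testing against functions orthogonal to low-degree polynomials comes from Tao's slice-rank argument [T], and is also used in [BHL].
* Random colourings are used to make petals disjoint in [ALWZ].
* In Section 5, the fibre description of progressions is from [EP], and Lemma 8 is a dual form of the Croot–Lev–Pach lemma [CLP].

We write $H$ for the binary entropy function, and use the standard estimate $\sum_{i\le\alpha n}\binom ni\le2^{H(\alpha)n}$ for $\alpha\le1/2$.

## 2. Isolated sets

In this section $\mathcal F$ is a $k$-sunflower-free family of $w$-subsets of a finite set $\Omega$, and
$$d=\lfloor(k-2)w/k\rfloor .$$
We identify sets with their indicator vectors, so real polynomials in variables $(z_a)_{a\in\Omega}$ can be evaluated on sets. For $Z\subseteq\Omega$, let $\mathcal F[Z]=\{B\in\mathcal F:B\subseteq Z\}$.

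Call $A\in\mathcal F[Z]$ *isolated in $Z$* if some polynomial of degree at most $d$ equals $1$ at $A$ and $0$ at every other member of $\mathcal F[Z]$.

**Lemma 5.** The number of sets isolated in $Z$ is at most the number of members of $\partial_d\mathcal F$ contained in $Z$. In particular, it is at most $\binom{|Z|}{d}$.

*Proof.* Let $P$ be the space of functions on $\mathcal F[Z]$ given by polynomials of degree at most $d$. It is spanned by the monomials $z_S=\prod_{a\in S}z_a$ with $|S|\le d$. On $w$-sets we have
$$\binom{w-|S|}{d-|S|}z_S=\sum_{S'\supseteq S,\ |S'|=d}z_{S'} ,$$
so the monomials with $|S|=d$ already span $P$. Such a monomial vanishes on $\mathcal F[Z]$ unless $S\subseteq Z$ and $S\in\partial_d\mathcal F$. This bounds $\dim P$.

For each isolated $A$, the function equal to $1$ at $A$ and $0$ elsewhere lies in $P$. These functions are linearly independent. ∎

The next lemma is the main step.

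**Lemma 6.** Let $A\in\mathcal F$, and let $W_1,\dots,W_k$ be pairwise disjoint subsets of $\Omega\setminus A$. Then $A$ is isolated in $A\cup W_j$ for at least one $j$.

*Proof.* Suppose not, and put $\mathcal F_j=\mathcal F[A\cup W_j]$. For each $j$, the function on $\mathcal F_j$ equal to $1$ at $A$ and $0$ elsewhere is not given by a polynomial of degree at most $d$. By linear duality there is $\nu_j:\mathcal F_j\to\mathbb R$ such that
$$\nu_j(A)=1,\qquad \sum_{B\in\mathcal F_j}\nu_j(B)\,p(B)=0\quad\text{whenever }\deg p\le d. \tag{1}$$
Define
$$T(B_1,\dots,B_k)=\prod_{a\in A}\ \prod_{i=2}^{k-1}\Big(\sum_{j=1}^k\mathbf 1[a\in B_j]-i\Big)$$
and
$$\Lambda=\sum_{B_1\in\mathcal F_1,\dots,B_k\in\mathcal F_k}T(B_1,\dots,B_k)\,\nu_1(B_1)\cdots\nu_k(B_k).$$
We compute $\Lambda$ in two ways.

First, $T$ has total degree at most $(k-2)w$ in the indicator vectors of $B_1,\dots,B_k$. Each of its monomials therefore has degree at most $d$ in the variables of some $B_j$. Summing that monomial first over this $B_j$ gives zero, by (1). Hence $\Lambda=0$.

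Second, suppose that $B_j\in\mathcal F_j$ for all $j$ and that $T(B_1,\dots,B_k)\ne0$. Then each element of $A$ lies in $B_j$ for exactly $0$, $1$ or $k$ indices $j$. Each element outside $A$ lies in $B_j$ for at most one index, because the $W_j$ are disjoint. So all the intersections $B_i\cap B_j$ with $i\neq j$ equal one set $K\subseteq A$.

Since $\mathcal F$ has no $k$-sunflower, two of the $B_j$ coincide. Thus $|K|=w$, which forces $B_1=\dots=B_k=K=A$. Only this tuple contributes to $\Lambda$, and so
$$\Lambda=T(A,\dots,A)=((k-2)!)^w\ne0 .$$
This is a contradiction. ∎

## 3. Proofs of Theorem 2 and Corollary 3

*Proof of Theorem 2.* Colour the elements of $\Omega$ independently and uniformly with $k$ colours. Let $C_1,\dots,C_k$ be the colour classes.

Fix $A\in\mathcal F$. By Lemma 6 with $W_j=C_j\setminus A$, and by symmetry, $A$ is isolated in $A\cup C_1$ with probability at least $1/k$. This event depends only on the colours outside $A$. It is therefore independent of the event $A\subseteq C_1$, which has probability $k^{-w}$.

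Hence the expected number of sets isolated in $C_1$ is at least $k^{-w-1}|\mathcal F|$. By Lemma 5, it is at most $k^{-d}|\partial_d\mathcal F|$. Comparing the two bounds proves the theorem. ∎

*Proof of Corollary 3.* Encode $x\in[D]^n$ as the $n$-set $\{(i,x_i):i\in[n]\}$. Sunflowers of vectors correspond exactly to sunflowers of sets. If $k\mid n$, Theorem 2 gives
$$V_k(D,n)\le k\cdot k^{2n/k}\binom{n}{2n/k}D^{(1-2/k)n}.$$
In general $\binom n{2n/k}\le(ek/2)^{2n/k}$. For $k=3$ we also have $3^{2n/3}\binom n{2n/3}\le4^n$. This proves both bounds when $k\mid n$, up to the factor $k$.

A Cartesian power of a sunflower-free set of vectors is sunflower-free. Indeed, in each block, the projections of a sunflower are either all equal or form a sunflower, and they cannot be all equal in every block. Hence $V_k(D,n)^{k\ell}\le V_k(D,k\ell n)$ for all $n$ and $\ell$. Taking $(k\ell)$-th roots and letting $\ell\to\infty$ completes the proof. ∎

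## 4. Proof of Theorem 1

We first turn Lemma 6 into a density bound for a single layer of the cube.

**Lemma 7.** Let $\mathcal G$ be a $k$-sunflower-free family of $s$-subsets of $[n]$, and put $m=\lfloor(n-s)/k\rfloor$. For every integer $0\le w\le s$, with $d=\lfloor(k-2)w/k\rfloor$,
$$\frac{|\mathcal G|}{\binom ns}\le k\,\frac{\binom{w+m}{d}}{\binom{w+m}{w}} .$$

*Proof.* Fix a set $K\subseteq[n]$ of size $s-w$. Put
$$\Omega=[n]\setminus K,\qquad \mathcal F=\{B\setminus K:\ K\subseteq B\in\mathcal G\}.$$
Then $\mathcal F$ is a $k$-sunflower-free family of $w$-subsets of $\Omega$.

Choose a uniformly random $w$-subset $A$ of $\Omega$. Then choose uniformly random pairwise disjoint $m$-subsets $W_1,\dots,W_k$ of $\Omega\setminus A$. This is possible because $|\Omega\setminus A|=n-s\ge km$.

For each $j$, conditionally on $Z_j=A\cup W_j$, the set $A$ is a uniformly random $w$-subset of $Z_j$. By Lemmas 6 and 5,
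$$\Pr[A\in\mathcal F]\le\sum_{j=1}^k\Pr[A\in\mathcal F\text{ and }A\text{ is isolated in }Z_j]\le k\,\frac{\binom{w+m}{d}}{\binom{w+m}{w}}.$$
Now average over a uniformly random $K$. The set $K\cup A$ is then a uniformly random $s$-set, so the left side averages to $|\mathcal G|/\binom ns$. ∎

**Parameters.** Put
$$\gamma=1-\frac2k,\qquad t=\gamma^{k/2},\qquad b=t^\gamma=\gamma^{(k-2)/2},\qquad \sigma=\sigma_k=1-\frac{2b}k,\qquad\rho=\sigma^{1/k}.$$
Since $t=\gamma b$, we have
$$b+\sigma=1+t. \tag{2}$$
Also $b=(1+1/y)^{-y}$ with $y=(k-2)/2$. This expression decreases to $1/e$ as $y$ grows. Therefore
$$\frac1e<b\le\frac1{\sqrt3},\qquad \sigma\ge1-\frac{2}{3\sqrt3}>0.615>b,\qquad \rho>0.85. \tag{3}$$

Let $\mathcal G\subseteq2^{[n]}$ be $k$-sunflower-free, and let $\mathcal G_s$ consist of its members of size $s$.

**Layers with $s\ge n/4$.** Put $m=\lfloor(n-s)/k\rfloor$ and $w=\lfloor mb/\sigma\rfloor$. By (3), $w\le m\le n/4\le s$, so Lemma 7 applies.

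Since $t<1$ and $d\le\gamma w$,
$$\binom{w+m}{d}\le(1+t)^{w+m}t^{-d}\le(1+t)^{w+m}b^{-w}. \tag{4}$$

Next consider the terms $u_i=\binom{w+m}{i}b^i\sigma^{w+m-i}$ in the expansion of $(b+\sigma)^{w+m}$. The ratios $u_{i+1}/u_i$ decrease with $i$. Whenever the terms concerned exist, our choice of $w$ gives
$$\frac{u_{w+1}}{u_w}=\frac{mb}{(w+1)\sigma}\le1,\qquad \frac{u_w}{u_{w-1}}=\frac{(m+1)b}{w\sigma}\ge1 .$$
So $u_w$ is a largest term. There are at most $n+1$ terms, and (2) yields
$$\binom{w+m}{w}\ge\frac{(1+t)^{w+m}\,b^{-w}\sigma^{-m}}{n+1}. \tag{5}$$

Combining Lemma 7 with (4) and (5), we obtain
$$|\mathcal G_s|\le k(n+1)\,\sigma^m\binom ns\le 2k(n+1)\,\rho^{\,n-s}\binom ns .$$
The last step uses $m\ge(n-s)/k-1$ and $\sigma>1/2$. By the binomial theorem, these layers contain at most $2k(n+1)(1+\rho)^n$ sets in total.

**Layers with $s<n/4$.** By (3), these contain at most
$$2^{H(1/4)n}<1.76^n<(1+\rho)^n$$
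sets.

Adding the two contributions gives $|\mathcal G|\le3k(n+1)(1+\rho)^n$. Finally, Bernoulli's inequality and (3) give
$$\rho=\Big(1-\frac{2b}k\Big)^{1/k}\le1-\frac{2b}{k^2}<1-\frac2{ek^2}.$$
This proves Theorem 1. ∎

## 5. Proof of Theorem 4

Let $M(j)=\sum_{0\le i\le j}\binom ni$, so that $M(j)=0$ for $j<0$. In this section polynomials are over $\mathbb F_2$. The degree of a function on $\mathbb F_2^n$ is the degree of its multilinear representation.

**Lemma 8.** Let $1\le j\le n$, and let $B\subseteq\mathbb F_2^n$ satisfy $|B|>2M(j-1)$. Then there is a polynomial $f$ of degree at most $n-2j$ such that $f(0)=1$ and $f$ vanishes outside $B+B$.

*Proof.* The functions of degree at most $n-j$ have codimension $M(j-1)$ among all functions on $\mathbb F_2^n$. Those that are also supported on $B$ form a subspace $U\subseteq\mathbb F_2^B$ with
$$\dim U\ge|B|-M(j-1)>|B|/2 .$$
Hence $U$ is not contained in its orthogonal complement in $\mathbb F_2^B$. Choose $g,h\in U$ with $\sum_ag(a)h(a)=1$, and put
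$$f(v)=\sum_{a\in\mathbb F_2^n}g(a)h(a+v).$$
Then $f(0)=1$, and $f(v)\ne0$ implies $v\in B+B$.

The polynomial $g(a)h(a+v)$ has total degree at most $2n-2j$ in $(a,v)$. A monomial survives summation over $a$ only if it involves all of $a_1,\dots,a_n$. So $\deg f\le n-2j$. ∎

### The group $\mathbb Z_4^n$

Let $A\subseteq\mathbb Z_4^n$ contain no four distinct elements in progression. Identify $\mathbb F_2^n$ with $\{0,1\}^n$, so that each element of $\mathbb Z_4^n$ is uniquely $r+2a$ with $r,a\in\{0,1\}^n$. Write $\oplus$ for addition in $\mathbb F_2^n$, and define the fibres
$$A_r=\{a\in\mathbb F_2^n:\ r+2a\in A\}.$$
We claim that
$$r\oplus s\notin(A_r\oplus A_r)\cap(A_s\oplus A_s)\qquad\text{whenever }r\ne s. \tag{6}$$

Suppose otherwise, and put $v=r\oplus s$. Choose $a,a'$ with $a,a\oplus v\in A_r$ and $a',a'\oplus v\in A_s$. Let $x=r+2a$ and $\delta=(s+2a')-x$. Then $2\delta=2v\ne0$, so $\delta$ has order four. The four distinct elements
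$$x=r+2a,\quad x+\delta=s+2a',\quad x+2\delta=r+2(a\oplus v),\quad x+3\delta=s+2(a'\oplus v)$$
all lie in $A$. This contradiction proves (6).

Let $j=\lceil0.446n\rceil$ and $R=\{r:|A_r|>2M(j-1)\}$. For each $r\in R$, let $f_r$ be the polynomial given by Lemma 8 for $A_r$. Consider the matrix
$$P=\big(f_r(r\oplus s)\big)_{r,s\in R}.$$
Each row is a polynomial in $s$ of degree at most $n-2j$, so $\operatorname{rank}P\le M(n-2j)$.

The diagonal entries of $P$ equal $1$, and (6) gives $P_{rs}P_{sr}=0$ for $r\ne s$. Thus the entrywise product of $P$ and $P^{\mathsf T}$ is the identity matrix. This product is a submatrix of $P\otimes P^{\mathsf T}$, so
$$|R|\le(\operatorname{rank}P)^2\le M(n-2j)^2 .$$

Counting small and large fibres separately,
$$|A|\le2^n\big(2M(j-1)+M(n-2j)^2\big)\le 2^n\big(2\cdot2^{H(0.446)n}+2^{2H(0.108)n}\big).$$
We have $H(0.446)<0.9916$, $2H(0.108)<0.988$ and $2^{1.9916}<3.977$. Hence $|A|\le3\cdot3.977^n$.

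Every Cartesian power $A^\ell$ is also progression-free, because an element of order four has order four in some block. Applying the bound to $A^\ell$ and letting $\ell\to\infty$ removes the factor $3$.

### The group $\mathbb Z_{12}^n$

This step follows [PP] directly. We use the following consequence of the Fox–Lovász removal lemma [FL], stated in [PP] with exponent approximately $13.901$:

> If $B\subseteq\mathbb Z_3^n$ has density $\beta$, then at least a $\beta^{14}$ proportion of all pairs $(x,h)\in(\mathbb Z_3^n)^2$ satisfy $x,x+h,x+2h\in B$. Pairs with $h=0$ are included.

Let $A\subseteq\mathbb Z_4^n\times\mathbb Z_3^n\cong\mathbb Z_{12}^n$ have density $\alpha$ and contain no twelve distinct elements in progression. For $r\in\mathbb Z_4^n$, let $A(r)=\{x:(r,x)\in A\}$. By the quoted result and convexity, a uniformly random triple $(r,x,h)$ satisfies
$$x,\ x+h,\ x+2h\in A(r) \tag{7}$$
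with probability at least $\alpha^{14}$.

Fix $x$ and $h\ne0$. The set of $r$ satisfying (7) contains no four distinct elements in progression. Otherwise $A$ would contain a coset of a subgroup isomorphic to $\mathbb Z_4\times\mathbb Z_3\cong\mathbb Z_{12}$, which is a twelve-term progression. By the first part, this set of $r$ has density at most $(3.977/4)^n$.

The case $h=0$ has probability $3^{-n}$. Therefore
$$\alpha^{14}\le3^{-n}+(3.977/4)^n\le2\cdot0.99425^n,$$
which gives $\alpha\le2\cdot0.9996^n$. This proves Theorem 4. ∎

Passing to cosets and combining Theorem 4 with [EG] and [PP], we conclude that $r_k(\mathbb Z_m^n)$ is exponentially smaller than $m^n$ whenever $3\le k\le\gcd(m,12)$.

## 6. What remains open

We have not determined $\mu_k$. The bounds now stand at
$$1.551\le\mu_3<1.8505,\qquad \frac{2}{ek^2}\le2-\mu_k\le O\Big(\frac{\log\log k}{k}\Big).$$
The Erdős–Rado conjecture also remains open. It amounts to Theorem 2 with $d=0$ and with some constant $C_k$ in place of $k$.
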